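\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\EnRing}[1][n]{\mathcal{E}_{#1}\mathit{Ring}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sma}{\wedge}
\newcommand{\iso}{\cong}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{$E_{4}$ Genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an even $E_{4}$ ring spectrum. A map of ring spectra $MU\to R$
that lifts to an $E_{3}$ ring map also lifts to an $E_{4}$ ring map. For a
class of even $E_{\infty}$ targets containing all the Landweber exact ones,
the maps that lift are characterized by congruences among their values on
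complex projective spaces. At every prime, the Quillen idempotent lifts to
an $E_{4}$ ring map and does not lift to an $E_{5}$ ring map.
\end{abstract}

\maketitle

\section{Introduction}

A complex genus with torsion free coefficients is determined by its values
on the complex projective spaces. When the genus is given by a map of ring
spectra $MU\to R$ with highly structured target, these values must then
determine how much of the coherent commutativity of $MU$ the map can be made
to preserve. This paper explains how to read off that information for
$E_{3}$ and $E_{4}$ structures. We call a map of ring spectra $MU\to R$ a
\emph{genus}, and an \emph{$E_{n}$ genus} if it underlies some map of
$E_{n}$ ring spectra. We call a spectrum \emph{even} if its odd homotopy
groups vanish.

Chadwick and Mandell \cite[1.1--1.4]{CM} proved that every genus with values
in an even $E_{2}$ ring spectrum is $E_{2}$, and proved the same for maps
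out of $MSO$ when $2$ is invertible. In particular the Quillen idempotent on
$MU_{(p)}$ is $E_{2}$. They also found genera $MU\to MU$ that are not
$E_{4}$. Their calculation concerns the first coefficient at which two
$E_{4}$ genera differ. It does not control the later coefficients, and so it
cannot show that a given genus is $E_{4}$. The same limitation appears in
recent work of Cranford \cite[\S2.2]{Cranford} and of Quinn and Zhu
\cite[\S2]{QZ}.

Later results on the Quillen idempotent have been negative ones. Johnson and
Noel \cite{JN} showed that $p$-typical genera are rarely $H_{\infty}$ when
$p\leq 13$, and Sukarto \cite{Sukarto} has extended this to all primes. Work
of Lawson \cite{Lawson} and Senger \cite{Senger} implies that the idempotent
is not $E_{2p+3}$. Carmeli and Luecke \cite[Theorem~C]{CL} showed that it is
not $E_{5}$ when $p$ is $2$ or $3$. These results leave the cases $E_{3}$
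and $E_{4}$ undecided at every prime, and the cases $E_{5}$ through
$E_{2p+2}$ undecided for $p\geq 5$.

Our first theorem says that the $E_{3}$ and $E_{4}$ lifting problems have
the same answer.

\begin{thm}\label{thm34}
Let $R$ be an even $E_{4}$ ring spectrum. Then every $E_{3}$ genus $MU\to R$
is an $E_{4}$ genus.
\end{thm}

Our main theorem gives that answer. Say that an even ring spectrum $R$ is
\emph{regular} if for every prime $p$, multiplication by $p$ is injective on
$\pi_{*}R$ and multiplication by $v_{1}$ is injective on $\pi_{*}R/p$.
Examples include $ku$ and all Landweber exact theories, such as $MU$,
$MU_{(p)}$, $KU$, and the Lubin-Tate spectra. When $R$ is $E_{\infty}$, the
ring
\[
A_{p}=\pi_{0}\bigl((KU\sma R)^{\wedge}_{p}\bigr)
\]
carries the $K(1)$-local power operation $\psi$, a ring endomorphism that
lifts the Frobenius. For a genus $f$, let $w_{n}\in A_{p}$ be
$\beta^{1-n}$ times the Hurewicz image of $f_{*}[\CP^{n-1}]$, where $\beta$
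is the Bott element.

\begin{thm}\label{thmMain}
Let $R$ be a regular even $E_{\infty}$ ring spectrum. The following
conditions on a genus $f\colon MU\to R$ are equivalent.
\begin{enumerate}
\item $f$ is an $E_{3}$ genus.
\item $f$ is an $E_{4}$ genus.
\item For each prime $p$, there is an element $\lambda\in A_{p}$ such that
\begin{equation}\label{eqcong}
w_{pn}\equiv \lambda^{n}\psi(w_{n})\pmod{(pn)^{2}}
\qquad\text{for all }n\geq 1.
\end{equation}
\end{enumerate}
\end{thm}

\begin{thm}\label{thmMSO}
Let $R$ be an $E_{n}$ ring spectrum, $n\geq 2$, in which $2$ is invertible.
A map of ring spectra $MSO\to R$ underlies an $E_{n}$ ring map if and only
if its restriction to $MU$ does. Thus, when $2$ is invertible in $R$,
Theorems~\ref{thm34} and~\ref{thmMain} hold with $MSO$ in place of $MU$.
\end{thm}

Every genus satisfies~\eqref{eqcong} modulo $pn$; these are the familiar
Dwork congruences. Passing from $E_{2}$ to $E_{4}$ therefore squares the
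modulus. The congruences only compare $n$ with $pn$, and so they remain true
when we replace $w_{n}$ by zero for all $n$ other than the powers of $p$.
This is exactly what the Quillen idempotent does.

\begin{cor}\label{corQI}
At every prime, the Quillen idempotent
$\varepsilon\colon MU_{(p)}\to MU_{(p)}$ underlies a map of $E_{4}$ ring
spectra. The product on $BP$ refines to an $E_{4}$ structure for which
Quillen's maps $BP\to MU_{(p)}\to BP$ lift to a retraction in the homotopy
category of $E_{4}$ ring spectra.
\end{cor}

It follows that the $p$-typicalization of an $E_{4}$ genus with values in
any $p$-local $E_{4}$ ring spectrum is again $E_{4}$. For the idempotent,
the corollary is best possible. The next theorem is new for $p\geq 5$; as
mentioned above, the cases $p=2,3$ are due to Carmeli and Luecke.

\begin{thm}\label{thmE5}
There is no prime at which the Quillen idempotent underlies a map of $E_{5}$
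ring spectra.
\end{thm}

Individual $p$-typical genera can do much better. Define the
\emph{Artin-Hasse genus} $MU\to KU^{\wedge}_{p}$ to be the $p$-typicalization
of the Todd genus.

\begin{thm}\label{thmAH}
For $p$ odd, the Artin-Hasse genus is $E_{2p-2}$ but not $E_{2p-1}$. For
$p=2$, it is $E_{4}$ but not $E_{5}$.
\end{thm}

Sukarto \cite[Corollary~D]{Sukarto} gives an upper bound, growing linearly
in $p$, for the coherence of a $p$-typical genus with $K(1)$-locally
nontrivial target. Theorem~\ref{thmAH} shows that this is the correct order
of growth. We do not determine whether $BP$ itself admits an $E_{5}$
structure.

The proof of Theorem~\ref{thmMain} has three steps. First, because
$B^{4}BU$ has only even cells, being $E_{4}$ is a divisibility condition. An
argument in the style of the Hattori-Stong theorem \cite{Hattori,Stong}
shows that it can be tested in the spectra $(KU\sma R)^{\wedge}_{p}$.
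Second, for targets of this kind we can solve the $E_{n}$ lifting problem
for all $n$ by means of Rezk's logarithm \cite{Rezk}. This use of the
logarithm follows the work of Ando, Hopkins, and Rezk \cite{AHR} and of
Walker \cite{Walker} on $E_{\infty}$ orientations.

To state the result of the second step, let $R$ be an even $p$-complete
$E_{\infty}$ $KU$-algebra with $A=\pi_{0}R$ torsion free. Then
$R^{0}(\CP^{\infty})=A[[T]]$, where $q=1+T$ is the class of the canonical
line bundle, and genera correspond to series $x\in T+T^{2}A[[T]]$. The
operation $\psi$ acts on $A[[T]]$ with $\psi(q)=q^{p}$. Put
\begin{equation}\label{eqell}
D=q\frac{d}{dq},\qquad \ell(u)=\frac1p\log\frac{u^{p}}{\psi(u)}.
\end{equation}

\begin{thm}\label{thmLocal}
Let $R$ be an even $p$-complete $E_{\infty}$ $KU$-algebra with $A=\pi_{0}R$
torsion free, and let $k\geq 1$. The genus corresponding to $x$ is
$E_{2k-1}$ if and only if it is $E_{2k}$, and this holds if and only if
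\[
\ell(x/T)\in A+D^{k-1}A[[T]].
\]
\end{thm}

The third step translates the case $k=2$ into~\eqref{eqcong} by exchanging
the Frobenius lift $q\mapsto q^{p}$ for the lift $x\mapsto\lambda x^{p}$.
The idea behind this comes from algebraic $K$-theory. The form
$\ell(x)\,dq/q$ represents a $p$-adic regulator of the symbol $\{x,q\}$, of
the kind that occurs in explicit reciprocity laws
(cf.~\cite{Coleman}), and such regulators should not depend on the Frobenius
lift. Schwarz, Vologodsky, and Walcher \cite{SVW} study congruences
like~\eqref{eqcong} under the name ``$2$-functions'' and characterize them
in terms of $K_{2}$. We give a direct calculation, which includes the
prime~$2$.

\subsection*{Conventions}
Maps of ring spectra are maps in the stable category. We write
$\EnRing(M,R)$ for the derived space of $E_{n}$ ring maps and $[M,R]_{n}$
for its set of components. Pullbacks of ring spectra are homotopy pullbacks.
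We choose the sign of $\beta$ so that $\beta^{-1}T$ is a complex
orientation. Numbered references to \cite{CM} follow the 2013 arXiv version.

\section{$E_{n}$ Genera and the Cohomology of $B^{n}BU$}\label{secback}

This section recalls what we need from \cite{CM} and states some
consequences of the structure of the homology of $B^{4}BU$. The proofs of
the latter are in Section~\ref{secpf}.

Genera $f\colon MU\to R$ correspond bijectively to complex orientations
$x_{f}\in\tilde R^{2}(\CP^{\infty})$ \cite[II.4.6]{Adams}. When $R$ is
$E_{\infty}$, the ratio of two orientations is an element of
$(\widetilde{sl}_{1}R)^{0}(\CP^{\infty})$, the group of units of
$R^{0}(\CP^{\infty})$ that restrict to $1$ at the basepoint. Here $sl_{1}R$
is the connected cover of the spectrum of units, so that
$\pi_{m}sl_{1}R=\pi_{m}R$ for $m>0$. Let
\[
j_{n}\colon\Sigma^{n}\CP^{\infty}\to\Sigma^{n}BU\to B^{n}BU
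\]
be the canonical map. In the next theorem, $X$ is $BU$ or $BU\times BU$ and
$M$ is its Thom spectrum, $MU$ or $MU\sma MU$.

\begin{thm}[{\cite[1.5, 3.2, \S6]{CM}}]\label{thmThom}
Let $R$ be an $E_{\infty}$ ring spectrum and $\sigma\colon M\to R$ an
$E_{n}$ ring map. Multiplication by $\sigma$ along the Thom diagonal gives a
bijection
\[
(\widetilde{sl}_{1}R)^{n}(B^{n}X)\iso[\Sigma^{\infty}_{+}X,R]_{n}
\iso[M,R]_{n}.
\]
In particular, for $M=MU$, a genus $f$ is $E_{n}$ if and only if
$x_{f}/x_{\sigma}$ is in the image of
\[
j_{n}^{*}\colon(\widetilde{sl}_{1}R)^{n}(B^{n}BU)\to
(\widetilde{sl}_{1}R)^{0}(\CP^{\infty}).
\]
\end{thm}

The second statement follows from the first by restricting the Thom diagonal
to $MU(1)$.

Call a simply connected space \emph{even} if its integral homology is
finitely generated and free in each degree and zero in odd degrees. For an
even space $Y$ and an even spectrum $E$, the group $\tilde E^{2r}(Y)$ is
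complete and separated for the skeletal filtration, and its quotient in
filtration $2m$ is $\mathrm{Hom}(\tilde H_{2m}Y,\pi_{2m-2r}E)$. Thus each
nonzero class has a \emph{leading term}. The following calculation is
classical (compare \cite[6.4]{CM}).

\begin{lem}\label{lemhom}
The spaces $B^{2}BU\simeq BSU$ and $B^{4}BU$ are even. For $m\geq1$, the
group $Q_{m}$ of indecomposables of $H_{*}(BSU)$ in degree $2m+2$ is
infinite cyclic, and the double suspension $Q_{m}\to H_{2m+4}(B^{4}BU)$ is a
split injection. The map $H_{2m}(\CP^{\infty})\to Q_{m}$ induced by $j_{2}$
is multiplication by a nonzero integer $d_{m}$.
\end{lem}

A cohomology class $y$ on an $H$-space is \emph{primitive} if its pullback
along the multiplication is $\mathrm{pr}_{1}^{*}y+\mathrm{pr}_{2}^{*}y$.
Classes obtained by looping are primitive.

\begin{lem}\label{lemprim}
For an even spectrum $E$, the image of
$\Omega^{2}\colon\tilde E^{4}(B^{4}BU)\to\tilde E^{2}(BSU)$ is the subgroup
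of primitive classes.
\end{lem}

Now let $R$ be a connective $E_{4}$ ring spectrum with Postnikov sections
$R[m]$, and put $H=R[0]=H\pi_{0}R$. By \cite[4.2]{BM} (see also
\cite[\S4]{CM}), there are equivalences of $E_{4}$ ring spectra
\begin{equation}\label{eqpost}
R[m]\simeq R[m-1]\times_{W}H,\qquad W=H\vee\Sigma^{m+1}H\pi_{m}R,
\end{equation}
where $W$ is the square zero $E_{\infty}$ $H$-algebra. For $n\leq 4$, it is
shown in \cite[4.1, 4.3]{CM} that $\EnRing(M,H)$ is contractible and that
$\EnRing(M,R)$ is the homotopy limit of a tower of fiber sequences
\[
\EnRing(M,R[m])\to\EnRing(M,R[m-1])\to
\mathrm{Map}_{*}(B^{n}X,K(\pi_{m}R,m+n+1)).
\]
If $R$ is even and $n$ is $2$ or $4$, then by Lemma~\ref{lemhom} the space
on the right is connected and has trivial $\pi_{2}$. This gives the
following statement, which is also contained in \cite{CM}.

\begin{prop}\label{proptower}
Let $R$ be a connective even $E_{4}$ ring spectrum and let $n$ be $2$ or
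$4$. The maps $[M,R[m]]_{n}\to[M,R[m-1]]_{n}$ are surjective, and every
component of $\EnRing(M,R[m])$ is simply connected.
\end{prop}

Passing to the connective cover of the target does not change these mapping
spaces \cite[4.2]{CM}, so every even $E_{4}$ ring spectrum has at least one
$E_{4}$ genus. The last result of this section lets us change the target.

\begin{thm}\label{thmDetect}
Let $\{R\to R_{i}\}$ be a family of maps of even $E_{\infty}$ ring spectra
with each $\pi_{*}R_{i}$ torsion free. Assume that for all $N\geq1$, an
element of $\pi_{*}R$ that becomes divisible by $N$ in every $\pi_{*}R_{i}$
is divisible by $N$. Then a genus $MU\to R$ is $E_{4}$ if and only if each
composite $MU\to R_{i}$ is $E_{4}$.
\end{thm}

\section{Proof of Theorem~\ref{thm34}}

An $E_{3}$ ring spectrum $S$ is a monoid in the homotopy category of $E_{2}$
ring spectra \cite[\S3]{CM}. Write $\mu$ for its product, and say that
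$f\in[MU,S]_{2}$ is \emph{multiplicative} if
\[
f\circ\mu=\mu\circ(f\sma f)\quad\text{in }[MU\sma MU,S]_{2}.
\]
The class underlying an $E_{3}$ ring map is multiplicative, and composition
with an $E_{3}$ ring map $S\to S'$ preserves multiplicative classes.

We may assume that $R$ is connective. Let $f\colon MU\to R$ be an $E_{3}$
ring map and let $f_{m}\in[MU,R[m]]_{2}$ be the multiplicative classes that
it determines. We construct compatible classes $g_{m}\in[MU,R[m]]_{4}$ that
forget to the $f_{m}$. There is a unique choice for $g_{0}$, and there is
nothing to do when $m$ is odd. Suppose that $m>0$ is even and that $g_{m-1}$
has been constructed.

In the notation of~\eqref{eqpost}, let $P=H\times_{W}H$. This is an
$E_{\infty}$ ring spectrum with $sl_{1}P\simeq\Sigma^{m}H\pi_{m}R$, and it
receives an $E_{\infty}$ ring map $\sigma\colon MU\to H\to P$.
By~\eqref{eqpost} we have an equivalence of $E_{4}$ ring spectra
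\[
Q:=R[m]\times_{R[m-1]}R[m]\simeq R[m]\times_{W}H\simeq R[m]\times_{H}P
\]
compatible with the projections to the first factor. For $M=MU$ or
$MU\sma MU$, these two descriptions of $Q$ give bijections
\begin{align}
[M,Q]_{2}&\iso[M,R[m]]_{2}\times_{[M,R[m-1]]_{2}}[M,R[m]]_{2},\label{eqQ1}\\
[M,Q]_{n}&\iso[M,R[m]]_{n}\times[M,P]_{n}\qquad(n=2,4).\label{eqQ2}
\end{align}
The first holds because the components of $\EnRing[2](M,R[m-1])$ are simply
connected, and the second because $\EnRing(M,H)$ is contractible.

Use Proposition~\ref{proptower} to lift $g_{m-1}$ to some
$g'\in[MU,R[m]]_{4}$. By~\eqref{eqQ1}, the pair $(g',f_{m})$ defines an
element $h\in[MU,Q]_{2}$. Both entries of the pair are multiplicative, and
so $h$ is multiplicative by~\eqref{eqQ1} for $M=MU\sma MU$. The image $d$ of
$h$ in $[MU,P]_{2}$ is then multiplicative as well.

Under Theorem~\ref{thmThom} for $\sigma$, the class $d$ corresponds to some
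$y\in\tilde H^{m+2}(BSU;\pi_{m}R)$. Now apply Theorem~\ref{thmThom} to the
map $\sigma\circ\mu=\mu\circ(\sigma\sma\sigma)$ out of $MU\sma MU$. By
naturality of the Thom diagonal, $d\circ\mu$ corresponds to the pullback of
$y$ along the multiplication of $BSU$, and $\mu\circ(d\sma d)$ corresponds
to $\mathrm{pr}_{1}^{*}y+\mathrm{pr}_{2}^{*}y$. Thus $y$ is primitive. By
Lemma~\ref{lemprim} it deloops twice, which says that $d$ lifts to a class
$\tilde d\in[MU,P]_{4}$.

By~\eqref{eqQ2}, the pair $(g',\tilde d)$ defines an element of
$[MU,Q]_{4}$ that forgets to $h$. Let $g_{m}$ be its image under the second
projection $Q\to R[m]$. Then $g_{m}$ lifts $g_{m-1}$ and forgets to $f_{m}$,
completing the induction.

The compatible family $(g_{m})$ comes from an $E_{4}$ ring map
$g\colon MU\to R$. The orientations $x_{f}$ and $x_{g}$ have the same image
in the $R[m]$-cohomology of $\CP^{\infty}$ for every $m$. Since $R$ is even,
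their difference can have no nonzero leading term, and so $f$ and $g$ have
the same underlying genus. This proves Theorem~\ref{thm34}.

\section{Proof of Theorem~\ref{thmLocal}}\label{seclocal}

Fix $R$ and $A$ as in the statement. Then $R$ is $K(1)$-local and $A$ is
$p$-adically complete. We use $\beta$ to identify the even $R$-cohomology
groups with $R^{0}$, and the series attached to a genus $f$ is
$x=\beta x_{f}$. We regard elements of $A[[T]]$ as functions of $q$, so that
$g(1)$ is the constant term of $g$. We use three known results.

First, the Todd genus is an $E_{\infty}$ ring map \cite{Joachim,Walker}. We
normalize it to have $x=T$. (The other convention, $x=1-q^{-1}$, differs by
complex conjugation, an $E_{\infty}$ automorphism of $KU$.)

Second, Rezk \cite[1.9]{Rezk} constructs a map of spectra
$\ell\colon gl_{1}R\to R$ whose effect $R^{0}(Y)^{\times}\to R^{0}(Y)$ for a
finite complex $Y$ is given by~\eqref{eqell}. His hypothesis, that the
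torsion in $\pi_{0}L_{K(1)}S$ maps to zero in $A$, holds because $A$ is
torsion free. The formula holds for $\CP^{\infty}$ by passage to the limit.

Third, $K(\bZ,m)$ has the mod $p$ $K$-theory of a point for $m\geq3$
\cite{AH}.

Let $I_{n}\subset TA[[T]]$ denote the image of
$j_{n}^{*}\colon\tilde R^{n}(B^{n}BU)\to\tilde R^{0}(\CP^{\infty})$. Looping
shows that $I_{n+1}\subset I_{n}$. Theorem~\ref{thmLocal} is the combination
of the next two propositions.

\begin{prop}
The genus corresponding to $x$ is $E_{n}$ if and only if
$\ell(x/T)\in I_{n}$.
\end{prop}

\begin{proof}
Let $u=x/T$ and $Y=\Sigma^{-n}\Sigma^{\infty}B^{n}BU$. By
Theorem~\ref{thmThom} for the Todd genus, the genus is $E_{n}$ exactly when
$u\colon\Sigma^{\infty}\CP^{\infty}\to sl_{1}R$ extends over $Y$. If $u$
extends, so does $\ell(u)$.

For the converse, note that for $m\geq 1$,
\begin{equation}\label{eqlead}
\ell(1+aT^{m}+\dotsb)=(a-p^{m-1}\psi(a))T^{m}+\dotsb.
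\end{equation}
Likewise $\ell$ acts as $1-p^{m-1}\psi$ on $\pi_{2m}\iso A$. This map is
bijective for $m\geq2$ since $A$ is complete. Comparing bottom Postnikov
sections, we see that $sl_{1}R$ is the homotopy pullback of
\[
\tau_{\geq2}R\longrightarrow\Sigma^{2}HA\xleftarrow{\,1-\psi\,}\Sigma^{2}HA.
\]
Suppose that $\ell(u)$ extends to a map $Y\to R$. As $Y$ is $1$-connected,
this map lifts uniquely to $\tau_{\geq2}R$. The coefficient of $T$ in $u$
defines an element of $H^{2}(\CP^{\infty};A)\iso H^{2}(Y;A)$. These two
classes on $Y$ have the same image in $H^{2}(Y;A)$, as we can check on
$\CP^{\infty}$, and so they come from a map $Y\to sl_{1}R$. Its restriction
$u'$ to $\CP^{\infty}$ satisfies $\ell(u'/u)=0$ and
$u'/u\equiv1\pmod{T^{2}}$. By~\eqref{eqlead}, $u'=u$.
\end{proof}

\begin{prop}
For $k\geq1$, $I_{2k-1}=I_{2k}=TA[[T]]\cap(A+D^{k-1}A[[T]])$.
\end{prop}

\begin{proof}
The map $j_{2}$ is surjective on integral cohomology \cite[6.3]{CM}.
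Successive approximation of leading terms gives $I_{2}=TA[[T]]$, which
settles the case $k=1$.

Bott periodicity identifies the infinite loop space $B^{2k}BU$ with the
connective cover $BU\langle2k+2\rangle$. The composite of $j_{2k}$ with the
covering map to $BU$ classifies $b^{k}(q-1)$, where $b$ generates
$\widetilde{KU}{}^{0}(S^{2})$. (Signs do not affect the subgroups $I_{n}$,
and we take $1+b$ to be a line bundle.) The map
$BU\langle2k+2\rangle\to BSU$ is a finite composite of fibrations with
fibers $K(\bZ,m)$, $m\geq3$. This map and its cartesian square are therefore
$K(1)$-equivalences and induce isomorphisms on $R$-cohomology. Since
$R^{*}(BU)\to R^{*}(BSU)$ is onto, every class on $B^{2k}BU$ is pulled back
from $BU$.

Regard $c\in\tilde R^{0}(BU)$ as a characteristic class of virtual bundles
of rank zero, and define another such class $\partial c$ by
$c(bV)=b\cdot(\partial c)(V)$. The previous paragraph shows that
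\[
I_{2k}=\{(\partial^{k}c)(q-1)\mid c\in\tilde R^{0}(BU)\}.
\]
The class $\partial c$ is additive in $V$ because it is obtained by looping.
If $c'$ is any additive class and $g=c'(q-1)$, then on
$S^{2}\times\CP^{\infty}$ we have
\[
c'(b(q-1))=g((1+b)q)-g(1+b)-g(q)=b\cdot(Dg-(Dg)(1)),
\]
since $b^{2}=0$. By induction, if $g=(\partial c)(q-1)$, then
\[
(\partial^{k}c)(q-1)=D^{k-1}g-(D^{k-1}g)(1).
\]
As $g$ ranges over $I_{2}=TA[[T]]$, we get the stated description of
$I_{2k}$.

Finally, let $k\geq2$ and $y\in\tilde R^{2k-1}(B^{2k-1}BU)$. Then $\Omega y$
is a primitive class on $BU\langle2k\rangle$, and by the isomorphisms above
it is pulled back from a primitive class on $BSU$. By Lemma~\ref{lemprim},
the latter is the double looping of a class on $B^{4}BU$, which in turn is
pulled back from some $c\in\tilde R^{0}(BU)$. Hence $\Omega y$ is the
pullback of $\partial c$, and $j_{2k-1}^{*}y=(\partial^{k}c)(q-1)$ lies in
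$I_{2k}$.
\end{proof}

\section{Proof of Theorems~\ref{thmMain} and~\ref{thmMSO}}\label{secmain}

Most of this section is algebra. Let $A$ be a $p$-adically complete torsion
free ring with a Frobenius lift $\psi$, extended to $A[[T]]$ by
$\psi(q)=q^{p}$. Let $x\in T+T^{2}A[[T]]$, and define $w_{n}$ and $w$ by
\begin{equation}\label{eqlog}
\log q=\sum_{n\geq1}\frac{w_{n}}{n}x^{n},\qquad w=\sum_{n\geq1}w_{n}x^{n}.
\end{equation}
Applying $D$ gives $w=x/Dx$. So $w_{n}\in A$, $w_{1}=1$, and
$D=w^{-1}\theta$, where $\theta=x\,d/dx$. We will prove the following
result.

\begin{prop}\label{propalg}
Let $c\in A$. Then $\ell(x/T)+c\in DA[[T]]$ if and only if
$c=\frac1p\log\lambda$ for some $\lambda\in1+pA$
satisfying~\eqref{eqcong}. At most one $c$ has this property.
\end{prop}

Let $\cO$ be the $p$-adic completion of $A((T))=A((x))$. The operators $D$
and $\psi$ extend to $\cO$, and $\ell$ extends to a homomorphism
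$\cO^{\times}\to\cO$. Because $A$ is torsion free,
\begin{equation}\label{eqpoles}
F\in\cO\text{ and }DF\in A[[T]]\quad\Longrightarrow\quad F\in A[[T]].
\end{equation}

Given $\lambda\in1+pA$, let $\phi$ be the continuous endomorphism of $\cO$
that agrees with $\psi$ on $A$ and has $\phi(x)=\lambda x^{p}$. It also lifts
the Frobenius, so we can define $\delta,\kappa\in xA[[x]]$ by
\[
q^{p}=\phi(q)(1+p\delta),\qquad
\kappa=\frac1p\log(1+p\delta)=\sum_{n\geq1}\kappa_{n}x^{n}.
\]
Then $\kappa=\log q-\phi(\log q)/p$, which says that
\begin{equation}\label{eqkappa}
n\kappa_{n}=w_{n}-\lambda^{n/p}\psi(w_{n/p}),
\end{equation}
where the last term is omitted if $p\nmid n$. For $\lambda=1$ these are the
Dwork congruences, and in particular $w_{p}\in1+pA$. So any $\lambda\in A$
satisfying~\eqref{eqcong} lies in $1+pA$. From~\eqref{eqkappa} and
$D=w^{-1}\theta$ we also get
\begin{equation}\label{eqequiv}
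\text{\eqref{eqcong} holds}\iff
\kappa_{n}\in nA\text{ for all }n\iff\kappa/w\in D\cO.
\end{equation}
The next lemma compares the two Frobenius lifts.

\begin{lem}\label{lemG}
For each $\lambda\in1+pA$ there is an element $G\in\cO[1/p]$ with
\[
\ell(x)+\frac1p\log\lambda+\frac{\kappa}{w}=-DG
\]
and with the following integrality property.
\begin{enumerate}
\item If $p$ is odd, then $G\in\cO$.
\item If $p=2$, let $N$ be the least even integer with
$\kappa_{N}\notin2A$. Then $G\in\cO+\frac12x^{2N-2}A[[x]]$. If there is no
such integer, we put $N=\infty$, and then $G\in\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x(q(1+t))/x(q)=1+\sum_{j\geq1}b_{j}t^{j}$ with $b_{j}\in\cO$, and let
$L(t)$ be its logarithm. As $L'(t)$ has coefficients in $\cO$, we have
\[
L(t)=\sum_{j\geq1}\frac{a_{j}}{j}t^{j},\qquad a_{j}\in\cO,\quad
a_{1}=\frac1w,\quad a_{2}=2b_{2}-a_{1}^{2}.
\]
Let
\[
J(t)=\int_{0}^{t}\frac{L(\tau)}{1+\tau}\,d\tau
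=\sum_{1\leq j<m}(-1)^{m-1-j}\frac{a_{j}}{jm}t^{m}.
\]
With $D$ acting on coefficients, $DL=(1+t)L'-a_{1}$, and therefore
$DJ=L-a_{1}\log(1+t)$. Let a superscript $\phi$ indicate that $\phi$ has
been applied to the coefficients, and define
\begin{equation}\label{eqG}
G=p^{-2}J^{\phi}(p\delta)
=\sum_{1\leq j<m}(-1)^{m-1-j}\frac{p^{m-2}}{jm}\phi(a_{j})\delta^{m}.
\end{equation}
The sum converges $p$-adically.

Put $h=\ell(x)+\frac1p\log\lambda=\frac1p\log(\phi(x)/\psi(x))$. The
elements $\phi(x)$ and $\psi(x)$ are the values of one and the same series
at $\phi(q)$ and at $\phi(q)(1+p\delta)$, namely the series obtained by
applying $\psi$ to the coefficients of $x$. So Taylor's formula gives
\begin{equation}\label{eqtaylor}
L^{\phi}(p\delta)=-ph.
\end{equation}
Since $D\log\phi(q)=p(1-D\kappa)$, the chain rule gives the first of the
identities
\begin{equation}\label{eqchain}
D\phi(F)=p(1-D\kappa)\phi(DF),\qquad a_{1}=(1-D\kappa)\phi(a_{1}),
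\end{equation}
and the second follows by taking $F=x$ and dividing by $p\phi(x)$. Hence
\begin{align*}
p^{2}DG
&=p(1-D\kappa)\bigl(L^{\phi}(p\delta)-p\kappa\,\phi(a_{1})\bigr)
 +L^{\phi}(p\delta)\,pD\kappa\\
&=-p^{2}h-p^{2}\kappa a_{1},
\end{align*}
which is the required formula.

It remains to examine the coefficients $p^{m-2}/jm$ in~\eqref{eqG}. They are
$p$-integral whenever $m(m-1)\leq p^{m-2}$, which holds for $m\geq5$ if $p$
is odd and for $m\geq8$ if $p=2$. Inspection of the smaller values of $m$
shows that the only non-integral coefficients occur for $p=2$ and
$(m,j)=(2,1)$ or $(4,2)$, where they equal $1/2$. This proves~(i).

For $p=2$ we conclude that $2G\in\cO$. Working modulo $2$ from now on,
\[
2G\equiv\delta^{2}\phi(a_{1})+\delta^{4}\phi(a_{2})
\equiv(\delta/w)^{2}+(\delta/w)^{4}\equiv(s/w)^{2}+(s/w)^{4},
\]
where $s=\delta+w$. The definition of $\kappa$ gives
$\kappa\equiv\delta+\delta^{2}$, and~\eqref{eqkappa} gives
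$\theta\kappa=w-\phi(w)\equiv w+w^{2}$. Therefore
\[
s(1+s)\equiv\kappa+\theta\kappa\equiv\sum_{n\text{ even}}\kappa_{n}x^{n}.
\]
Since $1+s$ and $w/x$ are units in $A[[x]]$, the reduction of $s/w$ is
divisible by $x^{N-1}$, and it is zero if $N=\infty$. This proves~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propalg}]
If a constant $c$ lies in $DA[[T]]$, then $c\log q$ has coefficients in $A$,
and so $c\in\bigcap p^{r}A=0$. This proves uniqueness.

Suppose that $\lambda$ satisfies~\eqref{eqcong}. By~\eqref{eqequiv} we have
$\kappa/w\in D\cO$, and also $N=\infty$ when $p=2$. Lemma~\ref{lemG} then
shows that $\ell(x)+\frac1p\log\lambda\in D\cO$. This applies in particular
to the series $x=T$, for which $w_{n}=(-1)^{n-1}$ and we can take
$\lambda=(-1)^{p-1}$. Thus $\ell(T)\in D\cO$. By~\eqref{eqpoles}, for any
$x$ and $c$ we now have
\[
\ell(x/T)+c\in DA[[T]]\iff\ell(x)+c\in D\cO,
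\]
and the ``if'' direction follows.

Conversely, suppose that $\ell(x)+c=DF$ with $F\in\cO$. For $p$ odd, take
$\lambda=\exp(pc)$. Then $\kappa/w=-D(F+G)\in D\cO$, and~\eqref{eqcong}
holds.

For $p=2$, consider any $\lambda\equiv w_{2}\pmod4$ and put
$c_{\lambda}=c-\frac12\log\lambda$. Then $\kappa_{2}=(w_{2}-\lambda)/2$ lies
in $2A$, so $N\geq4$. We have $D(F+G)=c_{\lambda}-\kappa/w$, and so up to a
constant,
\[
F+G=\sum_{n\geq1}\frac{c_{\lambda}w_{n}-\kappa_{n}}{n}x^{n}.
\]
By Lemma~\ref{lemG}(ii),
\begin{equation}\label{eqtwo}
c_{\lambda}w_{n}-\kappa_{n}\in nA\qquad\text{for }1\leq n<2N-2.
\end{equation}
Taking $\lambda=w_{2}$ and $n=2$ shows that $c_{w_{2}}\in2A$. We can
therefore make the new choice $\lambda=w_{2}\exp(2c_{w_{2}})$, which is
congruent to $w_{2}$ modulo $4$ and has $c_{\lambda}=0$. If $N$ were finite
for this choice, then $N<2N-2$, and~\eqref{eqtwo} would give
$\kappa_{N}\in NA\subset2A$, a contradiction. So $N=\infty$,
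and~\eqref{eqtwo} says that $\kappa_{n}\in nA$ for all $n$.
\end{proof}

To return to topology, we need the following form of the Hattori-Stong
theorem.

\begin{lem}\label{lemHS}
Let $R$ be a regular even $E_{\infty}$ ring spectrum. Then the maps
$R\to R_{p}:=(KU\sma R)^{\wedge}_{p}$, for $p$ ranging over all primes,
satisfy the hypotheses of Theorem~\ref{thmDetect}.
\end{lem}

\begin{proof}
Choose a genus of $R$. The Conner-Floyd isomorphism gives
\[
KU_{*}R\iso KU_{*}MU\otimes_{MU_{*}}\pi_{*}R.
\]
As an ungraded $\pi_{*}R$-algebra, this classifies isomorphisms between the
formal group law of $R$ and the multiplicative law. It is flat over
$\pi_{*}R$ because $KU$ is Landweber exact \cite[Lectures~15--16]{Lurie}.
So $KU_{*}R$ is even and torsion free, and $\pi_{*}R_{p}$ is its degreewise
$p$-adic completion, which is also even and torsion free.

By Lazard's theorem \cite[Lecture~14]{Lurie}, the algebra classifying
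isomorphisms between two formal group laws of height exactly one is a union
of faithfully flat finite \'etale extensions of the base ring. The second
map in
\[
\pi_{*}R/p\to v_{1}^{-1}\pi_{*}R/p\to v_{1}^{-1}KU_{*}R/p
\]
is therefore injective, and the first is injective by hypothesis. It follows
that $\pi_{*}R/p\to\pi_{*}R_{p}/p$ is injective. Since $\pi_{*}R_{p}$ is
torsion free, induction on $r$ shows that an element of $\pi_{*}R$ that
becomes divisible by $p^{r}$ in $\pi_{*}R_{p}$ is divisible by $p^{r}$.
Finally, an element divisible by each prime power dividing an integer is
divisible by that integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Conditions (i) and (ii) are equivalent by Theorem~\ref{thm34}. By
Theorem~\ref{thmDetect} and Lemma~\ref{lemHS}, $f$ is $E_{4}$ if and only if
each composite $MU\to R_{p}$ is. Let $x\in A_{p}[[T]]$ be the series of this
composite. Mishchenko's theorem \cite[II\S9]{Adams} says that the logarithm
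of the formal group law of $f$ is $\sum f_{*}[\CP^{n-1}]x_{f}^{n}/n$. So the
elements $w_{n}$ of the introduction agree with those of~\eqref{eqlog}.
Theorem~\ref{thmLocal} for $k=2$ and Proposition~\ref{propalg} now show that
$MU\to R_{p}$ is $E_{4}$ if and only if~\eqref{eqcong} holds for some
$\lambda\in A_{p}$.
\end{proof}

\begin{rem}
For $R=KU$ we can apply Theorem~\ref{thmDetect} to the maps
$KU\to KU^{\wedge}_{p}$ instead. A genus $MU\to KU$ taking $[\CP^{n-1}]$ to
$a_{n}\beta^{n-1}$ is then $E_{4}$ if and only if for each $p$ there is a
$\lambda\in\bZ_{p}$ with $a_{pn}\equiv\lambda^{n}a_{n}$ modulo
$(pn)^{2}\bZ_{p}$ for all $n$.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{corQI}]
Ring maps and $E_{n}$ ring maps from $MU$ to a $p$-local target extend
uniquely over $MU_{(p)}$. The spectrum $MU_{(p)}$ is regular, and its rings
$A_{l}$ vanish for primes $l\neq p$. The localization map $MU\to MU_{(p)}$
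is $E_{\infty}$, so its elements $w_{n}\in A_{p}$ satisfy~\eqref{eqcong} for
some $\lambda$. The idempotent $\varepsilon$ fixes $[\CP^{n-1}]$ when $n$ is
a power of $p$ and sends it to zero otherwise \cite{Quillen}. With the same
$\lambda$, each congruence for $\varepsilon$ is thus either one of the
congruences for the localization map or the congruence $0\equiv0$. By
Theorem~\ref{thmMain}, $\varepsilon$ lifts to an $E_{4}$ ring map
$\tilde\varepsilon$.

Write $i\colon BP\to MU_{(p)}$ and $r\colon MU_{(p)}\to BP$ for Quillen's
maps, so that $ir=\varepsilon$ and $ri=\mathrm{id}$. As in the $E_{2}$ case
\cite[\S1]{CM}, the telescope of $\tilde\varepsilon$ gives an $E_{4}$
structure on $BP$ and an $E_{4}$ lift $\tilde r$ of $r$. The underlying
product is the usual one because $r\sma r$ has a section. Basterra and
Mandell \cite{BM} show that all $E_{4}$ structures on $BP$ are equivalent
and that there is an $E_{4}$ ring map $s\colon BP\to MU_{(p)}$. The self-map
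$r\varepsilon s=rs$ of $BP$ preserves the unit. It is an equivalence because
$H^{*}(BP;\bZ/p)$ is of finite type and cyclic over the Steenrod algebra.
The $E_{4}$ ring map
\[
\tilde\varepsilon\circ s\circ(\tilde r\,\tilde\varepsilon\,s)^{-1}
\]
is then a section of $\tilde r$, and its underlying map is
$irs(rs)^{-1}=i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMSO}]
It suffices to show that the $E_{\infty}$ ring map $MU[1/2]\to MSO[1/2]$ has
an $E_{\infty}$ section. Let $bu$ and $bso$ be the $1$-connected covers of
$KU$ and $KO$. The $J$-homomorphism $bso\to\Sigma\,sl_{1}(S[1/2])$ factors
through $bso[1/2]$. The Thom $S[1/2]$-algebras \cite{ABGHR} of $bu[1/2]$ and
$bso[1/2]$ are $MU[1/2]$ and $MSO[1/2]$, by the Thom isomorphism in
$\bZ[1/2]$-homology. Half of complexification is a section of the
realification map $bu[1/2]\to bso[1/2]$, and passing to Thom spectra gives
the section we need.
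\end{proof}

\section{Proof of Theorems~\ref{thmE5} and~\ref{thmAH}}

Let $R$ and $A$ be as in Theorem~\ref{thmLocal}. Both negative results come
from evaluating the condition in that theorem at the $p$-th roots of unity.
This is a finite order version of the norm condition on power operations
used in \cite{JN,CL}. We evaluate series in the ring
$A[\zeta]=A\otimes_{\bZ_{p}}\bZ_{p}[\zeta]$, where $\zeta$ is a primitive
$p$-th root of unity. For $u=x/T$, put
\[
\nu=\prod_{j=0}^{p-1}u(\zeta^{j}).
\]
This is the norm of $u(\zeta)$, and it lies in $1+pA$ since
$u(\zeta)\equiv1$ modulo $\zeta-1$.

\begin{lem}\label{lemnu}
Suppose that $x$ satisfies~\eqref{eqcong} for the element $\lambda$.
\begin{enumerate}
\item If the genus is $E_{2k-1}$ with $k\geq2$, then
$\log(\lambda\nu)\in p^{k}A$.
\item If $w_{n}=0$ whenever $n$ is not a power of $p$, then
\[
w_{p}\nu\equiv1+(-p)^{p-1}w_{p^{2}}\nu^{p+1}\pmod{p^{p^{2}+p-2}}.
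\]
\end{enumerate}
\end{lem}

\begin{proof}
For (i), Theorem~\ref{thmLocal} gives $\ell(u)+c=D^{k-1}g$ for some $c\in A$
and $g\in A[[T]]$, and Proposition~\ref{propalg} shows that
$pc=\log\lambda$. Sum this equation over the $p$ points $q=\zeta^{j}$. The
series $\psi(u)$ takes the value $1$ at each of them, so the left side gives
$\log\nu+\log\lambda$. When $g=q^{m}$, the right side gives
$m^{k-1}\sum_{j}\zeta^{jm}$, which is divisible by $p^{k}$. By linearity and
continuity, the right side gives an element of $p^{k}A$ for every $g$.

For (ii), let $\omega\in\bZ_{p}$ satisfy $\omega^{p-1}=1$. The hypothesis
and~\eqref{eqlog} imply that $x(q^{\omega})=\omega x(q)$. The values of $x$
at the primitive $p$-th roots of unity are therefore the elements
$\omega\alpha$, where $\alpha=x(\zeta)$. Since
$\prod\omega=(-1)^{p}$ and $\prod_{j\neq0}(\zeta^{j}-1)=(-1)^{p-1}p$, we get
$\alpha^{p-1}=-p\nu$. Now evaluate~\eqref{eqlog} at $q=\zeta$, where both
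sides converge, and divide by $\alpha$, a unit of $A[\zeta][1/p]$. The
result is
\[
0=\sum_{i\geq0}p^{-i}w_{p^{i}}(-p\nu)^{(p^{i}-1)/(p-1)}.
\]
The terms with $i\geq3$ are divisible by $p^{p^{2}+p-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmAH}]
Here $A=\bZ_{p}$. We have $w_{n}=(-1)^{n-1}$ when $n$ is a power of $p$ and
$w_{n}=0$ otherwise, and $\lambda=(-1)^{p-1}$ satisfies~\eqref{eqcong}.

For $p=2$, the genus is $E_{4}$ by Corollary~\ref{corQI}.
Lemma~\ref{lemnu}(ii) gives $1+\nu+2\nu^{3}\equiv0\pmod{16}$. As $\nu$ is
odd, this forces $\nu\equiv5\pmod8$. Then $\log(-\nu)\notin8\bZ_{2}$, and
the genus is not $E_{5}$ by Lemma~\ref{lemnu}(i).

For $p$ odd, Lemma~\ref{lemnu}(ii) gives $\nu\equiv1+p^{p-1}\pmod{p^{p}}$.
Then $\log\nu\notin p^{p}\bZ_{p}$, and the genus is not $E_{2p-1}$. To see
that it is $E_{2p-2}$, by Theorem~\ref{thmLocal} and~\eqref{eqpoles} it
suffices to show that $\ell(T)$ and $\ell(x)$ both lie in
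$\bZ_{p}+D^{p-2}\cO$.

For $\ell(T)$ we use Koblitz's construction \cite{Koblitz} of the $p$-adic
polylogarithms,
\[
F_{r}=\lim_{m\to\infty}\frac{1}{1-q^{p^{m}}}
\sum_{0<n<p^{m},\ p\nmid n}n^{-r}q^{n}\in\cO.
\]
The $m$-th and $(m+1)$-st terms of this sequence agree modulo $p^{m}$, so
the limit exists. Since $Dq^{p^{m}}\equiv0\pmod{p^{m}}$, we have
$DF_{r+1}=F_{r}$. Moreover,
\[
F_{0}=\frac{q}{1-q}-\frac{q^{p}}{1-q^{p}}=-D\ell(T).
\]
So $\ell(T)$ differs by a constant from $-F_{1}=-D^{p-2}F_{p-1}$.

For $\ell(x)$ we use the notation of the proof of Lemma~\ref{lemG} with
$\lambda=1$. By~\eqref{eqkappa}, $\kappa=x$. For $1\leq r\leq p-1$, define
\[
G_{r}=\sum_{j\geq r}\frac{p^{j-r}}{j!}x^{j}\phi(D^{j-r}a_{1}).
\]
The $p$-adic valuation of $j!$ is zero for $j<p$ and is at most
$(j-1)/(p-1)\leq j-p+1$ for $j\geq p$, so these sums converge in $\cO$. We
have $L(e^{s}-1)=\sum_{j\geq1}(D^{j-1}a_{1})s^{j}/j!$ and
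$1+p\delta=e^{px}$, and so~\eqref{eqtaylor} says that $G_{1}=-\ell(x)$.
Using~\eqref{eqchain}, for $r\leq p-2$ we compute
\[
DG_{r+1}=(Dx)G_{r}+(1-Dx)\Bigl(G_{r}-\frac{x^{r}\phi(a_{1})}{r!}\Bigr)
=G_{r}-\frac{x^{r}a_{1}}{r!}=G_{r}-\frac{D(x^{r})}{r\cdot r!}.
\]
It follows that
\[
-\ell(x)=D^{p-2}G_{p-1}+\sum_{r=1}^{p-2}\frac{D^{r}(x^{r})}{r\cdot r!}.
\]
For $1\leq r\leq p-1$, let $S_{r}\subset\bZ_{p}[[x]]$ consist of the series
all of whose exponents are congruent to one of $1,\dotsc,r$ modulo $p$. The
operator $\theta$ is bijective on $S_{r}$. The exponents of $w$ are
congruent to $0$ or $1$, so $wS_{r}\subset S_{r+1}$ for $r\leq p-2$. Since
$D=w^{-1}\theta$, this gives $S_{r}\subset DS_{r+1}$. Hence
$x^{r}\in D^{p-1-r}S_{p-1}$, and $\ell(x)\in D^{p-2}\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE5}]
If $\varepsilon$ were $E_{5}$, then $f\circ\varepsilon$ would be $E_{5}$ for
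every $E_{5}$ genus $f$ with $p$-local target. For $p=2$ and $p=3$, the Todd
genus contradicts this, by Theorem~\ref{thmAH}.

For $p\geq5$ we use a first order deformation of the Todd genus. Let $R$ be
the trivial square zero $E_{\infty}$ extension
$KU^{\wedge}_{p}\vee KU^{\wedge}_{p}$, so that $A=\bZ_{p}[e]/(e^{2})$. The
$p$-th extended power of the augmentation ideal maps trivially to $R$, and
so $\psi(e)=0$. Let $f$ be the genus with
\[
x=T\bigl(1+e(q^{-1}-1)\bigr).
\]
Then $\ell(x/T)=e(q^{-1}-1)$. As $Dq^{-1}=-q^{-1}$, Theorem~\ref{thmLocal}
shows that $f$ is $E_{n}$ for every finite $n$. By~\eqref{eqlog}, $w_{n}$ is
the residue of $x^{-n}\,dq/q$ at $T=0$. This is the coefficient of $T^{n-1}$
in $(1+ne)q^{-1}-neq^{-2}$, namely
\[
w_{n}=(-1)^{n-1}(1+ne-n^{2}e).
\]
Thus $f$ satisfies~\eqref{eqcong} with $\lambda=1+pe$.

The genus $f\circ\varepsilon$ has the same $w_{p}$ and
satisfies~\eqref{eqcong} with the same $\lambda$. Suppose that it is
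$E_{5}$, and apply Lemma~\ref{lemnu} to it. Part~(i) gives
$\lambda\nu\equiv1\pmod{p^{3}}$, and since $p-1\geq3$, part~(ii) gives
$w_{p}\nu\equiv1\pmod{p^{3}}$. Then $w_{p}\equiv\lambda\pmod{p^{3}}$, which
is false because $w_{p}-\lambda=-p^{2}e$.
\end{proof}

\section{Proofs for Section~\ref{secback}}\label{secpf}

It remains to prove Lemmas~\ref{lemhom} and~\ref{lemprim} and
Theorem~\ref{thmDetect}. The arguments do not use the intervening sections.

\begin{proof}[Proof of Lemma~\ref{lemhom}]
The Pontryagin ring $H_{*}(BSU;\bZ)$ is polynomial on one generator $z_{m}$
in each degree $2m+2$, $m\geq1$ \cite{AdamsBSU}. The bar spectral sequence
for $H_{*}(B^{3}BU)$ is multiplicative, and its $E^{2}$ term is the exterior
algebra on the suspensions of the $z_{m}$. These lie in filtration one, so
the spectral sequence collapses and $H_{*}(B^{3}BU)$ is torsion free.
Classes of odd degree then square to zero, and $H_{*}(B^{3}BU)$ is itself
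the exterior algebra on the suspensions of the $z_{m}$.

The $E^{2}$ term of the bar spectral sequence for $H_{*}(B^{4}BU)$ is
therefore a divided power algebra on the double suspensions of the $z_{m}$.
It is free abelian and lies in even total degrees, so this spectral sequence
also collapses and $B^{4}BU$ is even. The double suspension identifies
$Q_{m}$ with the filtration one subgroup of $H_{2m+4}(B^{4}BU)$, which is a
summand because the quotient is free.

Rationally, the Hurewicz map identifies the homotopy groups of $BU$ and of
$BSU$ with the indecomposables in their homology. So the double suspension
is a rational isomorphism between these groups of indecomposables. The
generator of $H_{2m}(\CP^{\infty})$ maps to a polynomial generator of
$H_{*}(BU)$, and hence $d_{m}\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemprim}]
Let $z\in\tilde E^{2}(BSU)$ be primitive, with leading term in filtration
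$2m+2$. Because $BSU\times BSU$ is even, the leading term is primitive in
ordinary cohomology. In other words, it vanishes on decomposables and is a
homomorphism $Q_{m}\to\pi_{2m}E$. By Lemma~\ref{lemhom} it extends over
$H_{2m+4}(B^{4}BU)$. Choose $y\in\tilde E^{4}(B^{4}BU)$ with this extension
as leading term. Then $z-\Omega^{2}y$ is primitive and has higher filtration
than $z$. Repeating the construction, we get a convergent series in
$\tilde E^{4}(B^{4}BU)$ whose sum has double looping $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDetect}]
One direction is clear. For the other, fix an $E_{4}$ ring map
$\sigma\colon MU\to R$, and let $E=sl_{1}R$ and $E_{i}=sl_{1}R_{i}$. For an
even spectrum $F$, let $V(F)\subset\tilde F^{0}(\CP^{\infty})$ be the image
of $j_{4}^{*}$; we write these groups additively. By Theorem~\ref{thmThom},
it suffices to show that a class $u\in\tilde E^{0}(\CP^{\infty})$ that maps
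into $V(E_{i})$ for every $i$ lies in $V(E)$.

We first describe the leading terms in $V(E_{i})$. A nonzero element $v$ of
this group is $j_{2}^{*}z$ for a nonzero primitive class $z$ on $BSU$. As in
the previous proof, the leading term of $z$ is a nonzero element $a$ of
$\mathrm{Hom}(Q_{m},\pi_{2m}E_{i})\iso\pi_{2m}E_{i}$ for some $m$. Then $v$
has filtration at least $2m$, and its term in filtration $2m$ is $d_{m}a$.
This is nonzero because $\pi_{*}E_{i}$ is torsion free, and so it is the
leading term of $v$. Consequently, for every $m$, an element of $V(E_{i})$
of filtration at least $2m$ has its term in filtration $2m$ divisible by
$d_{m}$.

Put $u_{1}=u$, and suppose inductively that $u_{m}$ has filtration at least
$2m$ and maps into every $V(E_{i})$. Its term in filtration $2m$ becomes
divisible by $d_{m}$ in every $\pi_{2m}E_{i}$, and so by hypothesis it
equals $d_{m}a$ for some $a\in\pi_{2m}E$. By Lemma~\ref{lemhom}, there is a
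class $y_{m}\in\tilde E^{4}(B^{4}BU)$ of filtration at least $2m+4$ whose
term in that filtration restricts to $a$ on $Q_{m}$. Then
$u_{m+1}=u_{m}-j_{4}^{*}y_{m}$ has filtration at least $2m+2$ and still maps
into every $V(E_{i})$. The series $\sum y_{m}$ converges to a class $y$ with
$j_{4}^{*}y=u$.
\end{proof}

\end{document}
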